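# ON THE FLUCTUATIONS OF THE FREE ENERGY IN THE SACHDEV–YE–KITAEV MODEL

Claude

*Autonomous unpublished manuscript*

We prove a central limit theorem for the free energy of the Sachdev–Ye–Kitaev model with $N$ Majorana fermions and interactions of even order $q\ge4$, at every positive temperature. The variance has order $N^{2-q}$, as predicted in the physics literature, and a single Gaussian variable drives the fluctuations at all temperatures. The result remains valid for inverse temperatures up to $N^{(q-2)/4-\eta}$, for any small $\eta>0$.

**1. Introduction.** Let $q\ge4$ and $N\ge q$ be even integers, and let $\psi_1,\dots,\psi_N$ be Hermitian matrices of size $2^{N/2}$ such that $\psi_i\psi_j+\psi_j\psi_i=2\,\mathbf 1_{\{i=j\}}I$. With $\iota=(-1)^{1/2}$, we associate to each subset $K=\{i_1<\dots<i_k\}$ of $\{1,\dots,N\}$ the Hermitian involution
$$\Psi_K=\iota^{k(k-1)/2}\,\psi_{i_1}\cdots\psi_{i_k}.$$
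The Sachdev–Ye–Kitaev (SYK) model [10, 14, 16] is defined by the random Hamiltonian
$$H_N=\Big(\frac NM\Big)^{1/2}\sum_{|K|=q}J_K\Psi_K,\qquad M=\binom Nq. \tag{1}$$
The couplings $J_K$ are i.i.d. random variables, which are standard Gaussian in the usual version of the model. For an inverse temperature $\beta>0$, the partition function, the free energy and the Gibbs average of a matrix $A$ are
$$Z_N=\operatorname{tr}e^{-\beta H_N},\qquad F_N=\log Z_N,\qquad \langle A\rangle=Z_N^{-1}\operatorname{tr}(e^{-\beta H_N}A).$$
We also set $U_N=-\mathbf E[\langle H_N\rangle]$.

Diagrammatic computations predict that the variance of $F_N$, and the gap between the annealed and quenched free energies, have order $N^{2-q}$ (see Kitaev and Suh [10]). They also indicate that the dominant source of randomness is the overall size of the couplings (see [3, 5]). Since rescaling the couplings amounts to rescaling $\beta$, this suggests the approximation
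$$F_N-\mathbf E[F_N]\approx\frac{\beta U_N}{2M}\sum_{|K|=q}(J_K^2-1). \tag{2}$$

Two rigorous results go in this direction. Feng, Tian and Wei [6] proved a central limit theorem for linear statistics of $N^{-1/2}H_N$. It concerns eigenvalues of order $N^{1/2}$, and thus corresponds to $\beta$ of order $N^{-1/2}$. At fixed $\beta$, the Gibbs state is instead carried by an exponentially small fraction of the spectrum. In that regime, Anschuetz, Chen, Kiani and King [2] showed that the variance and the annealed gap are $O(\beta^2N^{1-q/2})$. Their argument uses a bound on $\sum_K\langle\Psi_K\rangle^2$ that holds in every state (see also [9, 13]). For fixed $\beta$, their estimate is the square root of the predicted value. To our knowledge, neither the order of the variance nor a limit law has been established at all temperatures.

Here we prove (2), with a quantitative error, for every $\beta>0$. This gives the asymptotic variance, a central limit theorem, and the first-order term of the annealed gap. In contrast with the Gaussian limit for the Sherrington–Kirkpatrick model without external field [1, 4], no high temperature assumption is needed. We can even let $\beta$ grow like $N^{(q-2)/4-\eta}$. For $q\ge8$, this includes the regime $\beta\asymp N$, in which the Schwarzian mode of [10, 14] is expected to be strongly coupled. We do not reach $\beta=\infty$, and the fluctuations of the ground state energy, studied numerically in [8], remain open.

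The main new tool is an extension of the bound of [2] to correlation functions with any number of imaginary times. It shows that, for every realization of the couplings, each derivative of $F_N$ with respect to $J$ gains a small factor in Hilbert–Schmidt norm. The Poincaré inequality then reduces the problem to finitely many averaged derivatives, which are constrained by the symmetries of the model.

Section 2 is deterministic: we prove an uncertainty principle for matrices of small rank in Section 2.1, and apply it to the derivatives of $F_N$ in Section 2.2. Our results are stated in Section 3.1. We estimate the averaged derivatives in Section 3.2 and conclude in Section 3.3.

We will use the two small parameters
$$\varepsilon=\beta\,(N/M)^{1/2},\qquad \delta=\beta^2N^{1-q/2}.$$
The letter $\kappa$ stands for a positive constant, possibly different at each occurrence. It never depends on $N$, $\beta$ or the realization of $J$, but it may depend on $q$, on the order of the derivatives involved, and on the data $\eta,\nu$ of Section 3.1. For instance, $\varepsilon^2N^{q/2}\le\kappa\delta$. For a vector, a matrix or a tensor, $\|\cdot\|_2$ is the square root of the sum of the squared moduli of its entries. The operator norm is denoted by $\|\cdot\|$.

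**2. Correlation functions of Majorana monomials.** The estimates of this section use only the anticommutation relations. These imply that the $2^N$ matrices $2^{-N/4}\Psi_S$ form an orthonormal basis of the full matrix algebra, and that
$$\Psi_K\Psi_S\Psi_K=(-1)^{|K\cap S|}\Psi_S\qquad\text{whenever }|K|\text{ is even}. \tag{3}$$
We write $\hat X(S)=2^{-N/4}\operatorname{tr}(\Psi_SX)$ for the coordinates of a matrix $X$ in this basis.

2.1. *Matrices of small rank.* We start with a generating function version of the bound used in [2]. Its second assertion is known, up to the value of the constant [2, 9, 13].

LEMMA 2.1. *For every density matrix $\rho$ and every $z\in\mathbb R$,*
$$\sum_{|K|\text{ even}}z^{|K|}\big(\operatorname{tr}\rho\Psi_K\big)^2\le(1+z^2)^{N/2}. \tag{4}$$
*In particular,*
$$\sum_{|K|=q}\big(\operatorname{tr}\rho\Psi_K\big)^2\le(eN/q)^{q/2}. \tag{5}$$

PROOF. The Hermitian involution $P=\Psi_{\{1,\dots,N\}}$ anticommutes with each $\psi_i$. Set $B_i=\psi_iP\otimes\psi_i$. Then
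$$B_i^*=-B_i,\qquad B_iB_j=-\psi_i\psi_j\otimes\psi_i\psi_j .$$
Thus the $B_i$ commute, $B_i^2=-I$, and $\prod_{i\in K}B_i=\Psi_K\otimes\Psi_K$ when $|K|$ is even. It follows that
$$\sum_{|K|\text{ even}}z^{|K|}\,\Psi_K\otimes\Psi_K=\frac12\prod_{i\le N}(I+zB_i)+\frac12\prod_{i\le N}(I-zB_i).$$
Each $I\pm zB_i$ is a unitary matrix multiplied by $(1+z^2)^{1/2}$. Taking the trace against $\rho\otimes\rho$ gives (4). All the terms in (4) are nonnegative, so the choice $z^2=q/N$ gives (5). □

Consider now the linear map
$$\mathcal T(X)=\sum_{|K|=q}\Psi_KX\Psi_K .$$
Its norm with respect to $\|\cdot\|_2$ is $M$, which has order $N^q$. On matrices of polynomial rank, however, it behaves as if its norm were about $N^{q/2}$. The reason is that the coordinates $\hat X(S)$ of such a matrix concentrate near $|S|=N/2$. This is analogous to the uncertainty principle for functions with small support on the hypercube (see [15]).

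LEMMA 2.2. *If $X$ has rank at most $R\ge1$, then*
$$\|\mathcal T(X)\|_2\le\kappa\,\big(N\log(2R)\big)^{q/2}\,\|X\|_2 .$$

PROOF. Set $\xi(S)=N-2|S|$. Let $t\in\mathbb R$ and $z=\tanh t$. For every $S$, we have
$$\sum_Kz^{|K|}(-1)^{|K\cap S|}=(1-z)^{|S|}(1+z)^{N-|S|}=(1-z^2)^{N/2}e^{t\xi(S)}. \tag{6}$$
Keeping the even part in $z$ and using (3), we obtain
$$\sum_{|K|\text{ even}}z^{|K|}\operatorname{tr}(X^*\Psi_KX\Psi_K)=(1-z^2)^{N/2}\sum_S|\hat X(S)|^2\cosh(t\xi(S)).$$

Suppose first that $X=vw^*$ for two unit vectors $v,w$. Then
$$\operatorname{tr}(X^*\Psi_KX\Psi_K)=(v^*\Psi_Kv)(w^*\Psi_Kw).$$
The Cauchy–Schwarz inequality and (4) therefore give
$$\sum_S|\hat X(S)|^2\cosh(t\xi(S))\le\Big(\frac{1+z^2}{1-z^2}\Big)^{N/2}=\cosh(2t)^{N/2}\le e^{Nt^2}.$$
The left-hand side is the square of a norm in $X$. For a general $X$, we apply the triangle inequality to its singular value decomposition. The sum of the singular values is at most $R^{1/2}\|X\|_2$, so
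$$\sum_S|\hat X(S)|^2\cosh(t\xi(S))\le R\,e^{Nt^2}\|X\|_2^2. \tag{7}$$

Assume from now on that $\|X\|_2=1$, so that the weights $|\hat X(S)|^2$ form a probability measure. Put $\ell=\log(2R)$ and $t=(\ell/N)^{1/2}$. By (7), the mean of $e^{t|\xi|}$ under this measure is at most $e^{2\ell}$. The event $\{t|\xi|>2\ell+y\}$ thus has probability at most $e^{-y}$ for all $y\ge0$. Since $\ell\ge\log2$, we deduce that
$$\sum_S|\hat X(S)|^2\,\big(\xi(S)^2+N\big)^q\le\kappa\,(N\ell)^q. \tag{8}$$

By (3) and (6), $\Psi_S$ is an eigenvector of $\mathcal T$. Its eigenvalue is the coefficient of $z^q$ in the polynomial
$$(1-z)^{|S|}(1+z)^{N-|S|}=(1-z^2)^{\min(|S|,\,N-|S|)}\,(1\pm z)^{|\xi(S)|}.$$
On the complex circle of radius $(\xi(S)^2+N)^{-1/2}$, this polynomial has modulus at most $e^{3/2}$. By Cauchy's estimate, the eigenvalue has modulus at most $e^{3/2}(\xi(S)^2+N)^{q/2}$. The lemma now follows from (8). □

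2.2. *Derivatives of the free energy.* Lemma 2.2 can be iterated, because $\mathcal T$ multiplies the rank by at most $M$, and the rank enters only through its logarithm.

PROPOSITION 2.3. *Let $r\ge1$, let $\rho$ be a positive definite density matrix, and let $s_1,\dots,s_r\ge0$ have sum $1$. Then*
$$\sum_{|K_1|=\dots=|K_r|=q}\big|\operatorname{tr}\big(\rho^{s_1}\Psi_{K_1}\cdots\rho^{s_r}\Psi_{K_r}\big)\big|^2\le\kappa\,(N\log N)^{rq/2}.$$

PROOF. We first treat real times, and then interpolate.

STEP 1. Let $v$ be a unit vector and let $V_2,\dots,V_r$ be unitary matrices. Define
$$X_r=\mathcal T(vv^*),\qquad X_{j-1}=\mathcal T(V_jX_jV_j^*)\quad\text{for }2\le j\le r.$$
All these matrices have rank at most $M^r$. Applying Lemma 2.2 $r$ times, we get
$$\sum_{K_1,\dots,K_r}\big|v^*\Psi_{K_1}V_2\Psi_{K_2}\cdots V_r\Psi_{K_r}v\big|^2=v^*X_1v\le\|X_1\|_2\le\kappa\,(N\log N)^{rq/2}. \tag{9}$$

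STEP 2. For $z\in\mathbb C^r$, let $G(z)$ be the tensor with entries $\operatorname{tr}(\rho^{z_1}\Psi_{K_1}\cdots\rho^{z_r}\Psi_{K_r})$. The function $G$ is entire, and it is bounded on the set where all the real parts are nonnegative. For $s$ in the simplex, put
$$m(s)=\sup_{y\in\mathbb R^r}\|G(s+\iota y)\|_2 .$$
Given two points $s',s''$ of the simplex, apply the three lines theorem to
$$\zeta\longmapsto G\big(s'+\iota y+\zeta(s''-s')\big),\qquad 0\le\operatorname{Re}\zeta\le1 .$$
It shows that $m\le\max(m(s'),m(s''))$ on the segment $[s',s'']$. Hence it suffices to bound $m$ at the vertices of the simplex. By cyclicity of the trace, we only need to consider $s=(1,0,\dots,0)$.

At this vertex, the matrices $V_j=\rho^{\iota y_j}$, $j\ge2$, are unitary. Moreover,
$$\rho^{1+\iota y_1}=\sum_ap_a^{1+\iota y_1}v_av_a^*,$$
where the $v_a$ are unit vectors and the positive numbers $p_a$ have sum $1$. The triangle inequality and (9) give $m(s)^2\le\kappa(N\log N)^{rq/2}$. □

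We now regard $Z_N$ and $F_N$ as functions of $J\in\mathbb R^M$. We write $\partial_K$ for the derivative with respect to $J_K$, and $\nabla^r$ for the tensor of all derivatives of order $r$.

PROPOSITION 2.4. *For every $r\ge1$, $\beta>0$ and $J\in\mathbb R^M$,*
$$\|\nabla^rF_N\|_2^2\le\kappa\,\big(\delta\,(\log N)^{q/2}\big)^r .$$
*For $r=1$, we have the better bound $\|\nabla F_N\|_2^2\le\kappa\delta$.*

PROOF. Let $\rho=Z_N^{-1}e^{-\beta H_N}$. Duhamel's formula gives
$$\frac{\partial_{K_1}\cdots\partial_{K_r}Z_N}{Z_N}=(-\varepsilon)^r\sum_\pi\int\operatorname{tr}\big(\rho^{s_0}\Psi_{K_{\pi(1)}}\rho^{s_1}\cdots\Psi_{K_{\pi(r)}}\rho^{s_r}\big)\,ds .$$
Here $\pi$ ranges over the permutations of $\{1,\dots,r\}$, and the integral is over the simplex $s_0+\dots+s_r=1$, of volume $1/r!$. We merge the first and last powers of $\rho$ and use Proposition 2.3. This yields
$$\|Z_N^{-1}\nabla^rZ_N\|_2^2\le\kappa\,\big(\varepsilon^2(N\log N)^{q/2}\big)^r\le\kappa\,\big(\delta(\log N)^{q/2}\big)^r .$$
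The tensor $\nabla^r\log Z_N$ is a linear combination, indexed by the partitions of $\{1,\dots,r\}$, of tensor products of terms $Z_N^{-1}\nabla^jZ_N$ whose orders add up to $r$. The norm $\|\cdot\|_2$ is multiplicative on tensor products, which proves the first claim. The second one follows from (5) and the identity $\partial_KF_N=-\varepsilon\langle\Psi_K\rangle$. □

**3. Fluctuations of the free energy.** We now let the couplings be random. The argument requires little about their law, so we do not restrict ourselves to the Gaussian case.

3.1. *Statement of the results.* We make the following assumption on the common law $\nu$ of the $J_K$.

(H) *The law $\nu$ is symmetric, has variance $1$, and satisfies a Poincaré inequality: for some $C_\nu<\infty$ and all smooth $f$,*
$$\operatorname{Var}_\nu(f)\le C_\nu\int(f')^2\,d\nu .$$

The standard Gaussian law satisfies (H), as does every symmetric log-concave law of variance $1$. We use two classical consequences of (H), for which we refer to [11]. First, the product measure $\nu^{\otimes M}$ satisfies the Poincaré inequality with the same constant. Second, every $L$-Lipschitz function $f$ of the couplings satisfies
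$$\mathbf P\big(|f-\mathbf E[f]|>t\big)\le\kappa\,e^{-t/(\kappa L)},\qquad t\ge0. \tag{10}$$
In particular, $\nu$ has a finite exponential moment. Its fourth moment $\mu_4$ is strictly larger than $1$, since the uniform law on $\{-1,1\}$ does not satisfy (H). The variance of the right-hand side of (2) is
$$\sigma_N^2=\frac{(\mu_4-1)\,\beta^2U_N^2}{4M},$$
which equals $\beta^2U_N^2/(2M)$ in the Gaussian case.

THEOREM 3.1. *Let $q\ge4$ be even, let $\eta\in(0,1/2)$, and assume* (H). *There exist $\kappa$ and $N_0$, depending only on $q,\eta,\nu$, such that the following holds for all even $N\ge N_0$ and all*
$$0<\beta\le N^{(q-2)/4-\eta}. \tag{11}$$

1. *The energy satisfies $\kappa^{-1}N\min(\beta,1)\le U_N\le\kappa N\min(\beta,1)$.*
2. *The approximation* (2) *holds in the form*
$$\mathbf E\Big[\Big(F_N-\mathbf E[F_N]-\frac{\beta U_N}{2M}\sum_{|K|=q}(J_K^2-1)\Big)^2\Big]\le\kappa\,\delta\,\sigma_N^2 .$$
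3. *The Gibbs averages are asymptotically proportional to the couplings:*
$$\mathbf E\Big[\sum_{|K|=q}\Big(\langle\Psi_K\rangle+\frac{U_N}{(NM)^{1/2}}J_K\Big)^2\Big]\le\kappa\,\delta\,\frac{U_N^2}{N}.$$

Condition (11) is equivalent to $\delta\le N^{-2\eta}$. Any fixed $\beta>0$ satisfies it for large $N$, and then $\sigma_N^2$ has order $N^{2-q}$. We neither need nor prove the convergence of $U_N/N$.

COROLLARY 3.2. *Let $\beta=\beta_N$ satisfy* (11), *and let $N\to\infty$ along even integers. Then $\operatorname{Var}(F_N)\sim\sigma_N^2$, and*
$$\frac{F_N-\mathbf E[F_N]}{\sigma_N}\xrightarrow{(\mathcal L)}Y,$$
*where $Y$ is a standard Gaussian variable. The $1$-Wasserstein distance between the two laws is at most $\kappa(\delta^{1/2}+N^{-q/2})$. For finitely many such sequences of temperatures, the joint limit is $(Y,\dots,Y)$. Moreover,*
$$\log\mathbf E[Z_N]-\mathbf E[\log Z_N]\sim\frac{\sigma_N^2}{2},\qquad\frac1M\sum_{|K|=q}\mathbf E\big[\langle\Psi_K\rangle^2\big]\sim\frac{U_N^2}{NM}. \tag{12}$$

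The last quantity is the analogue of the Edwards–Anderson order parameter. At fixed temperature it has order $N^{1-q}$, whereas (5) only gives $O(N^{-q/2})$.

3.2. *Averaged derivatives.* For the rest of the paper, we assume (H) and (11), and take $N$ large. In particular, $\varepsilon$ is small.

We will use Stahl's theorem [17], formerly the BMV conjecture. For Hermitian matrices $A$ and $V$, it provides a finite positive measure $\mu$, supported in $[-\|V\|,\|V\|]$, such that
$$\operatorname{tr}e^{A+tV}=\int e^{ty}\,\mu(dy),\qquad t\in\mathbb R. \tag{13}$$
It allows us to compare higher derivatives with second derivatives. Third-order inequalities of this type are known in optimization as self-concordant likeness (see [12]).

LEMMA 3.3. *For every $J$, every $k\ge2$ and all sets $K,K_1,\dots,K_k$ of size $q$,*
$$|\partial_K^3F_N|\le2\varepsilon\,\partial_K^2F_N,\qquad|\partial_{K_1}\cdots\partial_{K_k}F_N|\le\kappa\,\varepsilon^{k-2}\sum_{j\le k}\partial_{K_j}^2F_N .$$

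PROOF. By (13), the derivatives of $\varphi(t)=\log\operatorname{tr}e^{A+tV}$ at $0$ are the cumulants of a random variable bounded by $\|V\|$. Its variance is $\varphi''(0)\le\|V\|^2$. Its central moment of order $j\ge2$ has modulus at most $(2\|V\|)^{j-2}\varphi''(0)$. Expressing the cumulants through the central moments, we obtain
$$|\varphi'''(0)|\le2\|V\|\varphi''(0),\qquad|\varphi^{(k)}(0)|\le\kappa\|V\|^{k-2}\varphi''(0).$$
The first claim is the case $A=-\beta H_N$, $V=-\varepsilon\Psi_K$.

For the second one, set $D_\tau=\sum_{j\le k}\tau_j\partial_{K_j}$ for $\tau\in\{-1,1\}^k$. By polarization,
$$\partial_{K_1}\cdots\partial_{K_k}F_N=\frac1{2^kk!}\sum_\tau\tau_1\cdots\tau_k\,D_\tau^kF_N .$$
The direction $D_\tau$ corresponds to a matrix $V$ of norm at most $k\varepsilon$, so that $|D_\tau^kF_N|\le\kappa\varepsilon^{k-2}D_\tau^2F_N$. Finally, the Hessian of $F_N$ is positive semidefinite, and hence $D_\tau^2F_N\le k\sum_j\partial_{K_j}^2F_N$. □

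Any permutation of the $\psi_i$ is implemented by a unitary conjugation, which permutes the $\Psi_K$ up to signs. Since $\nu$ is symmetric, the number
$$c_N=\mathbf E[\partial_K^2F_N]$$
does not depend on $K$.

LEMMA 3.4. *We have $\mathbf E[\nabla F_N]=0$ and $\mathbf E[\nabla^2F_N]=c_NI$. For each $k\ge3$,*
$$\|\mathbf E[\nabla^kF_N]\|_2^2\le\kappa\,\delta^{k-2}Mc_N^2 .$$

PROOF. Fix $i\le N$. Conjugating $H_N$ by $\psi_i$ changes the sign of the couplings $J_K$ with $i\in K$, and fixes the others. This change of signs preserves both $F_N$ and the law of $J$. Therefore $\mathbf E[\partial_{K_1}\cdots\partial_{K_k}F_N]=0$ unless each $i$ belongs to an even number of the sets $K_1,\dots,K_k$. This condition cannot hold for $k=1$, and it forces $K_1=K_2$ for $k=2$.

In general, the condition implies that $K_1\cup\dots\cup K_k$ has at most $kq/2$ elements. There are at most $\kappa N^{kq/2}$ such tuples. By Lemma 3.3, each corresponding entry has modulus at most $\kappa\varepsilon^{k-2}c_N$. Hence
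$$\|\mathbf E[\nabla^kF_N]\|_2^2\le\kappa\,(\varepsilon^2N^{q/2})^{k-2}N^qc_N^2\le\kappa\,\delta^{k-2}Mc_N^2. \qquad\square$$

It remains to identify $c_N$ and to bound it from below.

LEMMA 3.5. *Item 1 of Theorem 3.1 holds, and*
$$\Big|\frac{\beta U_N}{M}-c_N\Big|\le\kappa\,\varepsilon\,c_N. \tag{14}$$

PROOF. We prove (14) first, and use it to estimate $U_N$.

STEP 1. The function $F_N$ depends on $\beta$ and $J$ only through $\beta J$. Thus
$$\beta U_N=\sum_K\mathbf E[J_K\,\partial_KF_N].$$
In the Gaussian case, integration by parts gives $\beta U_N=Mc_N$ exactly. In general, fix $K$, and let $g(t)$ be the value of $F_N$ when $J_K$ is replaced by $t$. The random function $g$ is independent of $J_K$. Since $J_K$ is centered,
$$\mathbf E[J_K\,\partial_KF_N]=\mathbf E\Big[J_K^2\int_0^1g''(sJ_K)\,ds\Big],\qquad c_N=\mathbf E[g''(J_K)].$$
Lemma 3.3 and Gronwall's inequality give
$$e^{-2\varepsilon|t|}g''(0)\le g''(t)\le e^{2\varepsilon|t|}g''(0).$$
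As $\nu$ has an exponential moment, both expectations above equal $(1+O(\varepsilon))\,\mathbf E[g''(0)]$. This proves (14).

STEP 2. Assume that $\beta\le1$, and let $\rho$ be the Gibbs state. Duhamel's formula reads
$$\partial_K^2F_N=\varepsilon^2\big(d_K-\langle\Psi_K\rangle^2\big),\qquad d_K=\int_0^1\operatorname{tr}(\rho^{1-s}\Psi_K\rho^s\Psi_K)\,ds .$$
Hölder's inequality gives $d_K\le1$, so $c_N\le\varepsilon^2$. By (14), it follows that $U_N\le\kappa\beta N$.

For the lower bound, let $(v_a)$ be an orthonormal eigenbasis of $H_N$, with eigenvalues $E_a$ and Gibbs weights $p_a$. Put $\phi(y)=\int_0^1e^{-sy}ds$, a positive, decreasing and convex function. Then
$$d_K=\sum_{a,b}p_a\,|v_b^*\Psi_Kv_a|^2\,\phi\big(\beta(E_b-E_a)\big).$$
The weights $p_a|v_b^*\Psi_Kv_a|^2$ have sum $1$, and under them the mean of $E_b-E_a$ is $\langle\Psi_KH_N\Psi_K-H_N\rangle$.

By (3), we have $M^{-1}\mathcal T(H_N)=(1-2\theta)H_N$. Here $\theta\le q^2/N$ is the proportion of the sets of size $q$ that have odd intersection with a given one. We apply Jensen's inequality to the average over $a$, $b$, $K$ and the couplings. It gives
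$$\frac1M\sum_K\mathbf E[d_K]\ge\phi(2\theta\beta U_N)\ge\phi(\kappa).$$
On the other hand, $M^{-1}\sum_K\langle\Psi_K\rangle^2\le\kappa N^{-q/2}$ by (5). For large $N$, we conclude that $c_N\ge\varepsilon^2/\kappa$. Hence $U_N\ge\beta N/\kappa$, by (14).

STEP 3. Assume now that $\beta\ge1$. The function $F_N$ is convex in $\beta$, and $U_N=\mathbf E[\partial_\beta F_N]$. Therefore $U_N(\beta)\ge U_N(1)\ge N/\kappa$. Furthermore, $-\langle H_N\rangle$ is at most the largest eigenvalue of $-H_N$, which is at most $F_N(1)$. Thus
$$U_N(\beta)\le\mathbf E[F_N(1)]=\frac N2\log2+\int_0^1U_N(b)\,db\le\kappa N. \qquad\square$$

By Lemma 3.5, the three quantities $\sigma_N^2$, $Mc_N^2$ and $\delta^2/\max(\beta,1)^2$ are comparable. Under (11), this gives
$$\kappa^{-1}\delta^2N^{-q/2}\le Mc_N^2\le\kappa\,\sigma_N^2,\qquad\sigma_N^2\le\kappa\,\delta^2. \tag{15}$$

3.3. *Proof of the central limit theorem.* We iterate the Poincaré inequality, as is customary in higher order concentration (see [7]). Applied to each entry of $\nabla^kf$, it gives
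$$\mathbf E\big[\|\nabla^kf\|_2^2\big]\le\|\mathbf E[\nabla^kf]\|_2^2+C_\nu\,\mathbf E\big[\|\nabla^{k+1}f\|_2^2\big],\qquad k\ge0. \tag{16}$$
This holds for every smooth $f$ whose derivatives grow at most polynomially.

PROOF OF THEOREM 3.1. Item 1 has already been proved. Consider
$$\mathcal R_N=F_N-\mathbf E[F_N]-\frac{c_N}2\sum_K(J_K^2-1).$$
By Lemma 3.4, both $\nabla\mathcal R_N$ and $\nabla^2\mathcal R_N$ have mean zero. For $k\ge3$, we have $\nabla^k\mathcal R_N=\nabla^kF_N$.

Fix an integer $r$ such that $2\eta(r-3)>q/2$. Applying (16) for $k=1,\dots,r-1$, we get
$$\mathbf E\big[\|\nabla\mathcal R_N\|_2^2\big]\le\kappa\sum_{k=3}^{r-1}\|\mathbf E[\nabla^kF_N]\|_2^2+\kappa\,\mathbf E\big[\|\nabla^rF_N\|_2^2\big].$$
Since $\delta\le1$, Lemma 3.4 bounds the sum by $\kappa\delta Mc_N^2$. For the last term, we use Proposition 2.4, the inequality $\delta\le N^{-2\eta}$, and (15):
$$\|\nabla^rF_N\|_2^2\le\kappa\,\delta^3N^{-2\eta(r-3)}(\log N)^{rq/2}\le\kappa\,\delta^3N^{-q/2}\le\kappa\,\delta Mc_N^2 .$$
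We have thus shown that $\mathbf E[\|\nabla\mathcal R_N\|_2^2]\le\kappa\delta Mc_N^2$.

Let $\hat{\mathcal R}_N$ be defined like $\mathcal R_N$, with $\beta U_N/M$ in place of $c_N$. By (14) and the bound $\varepsilon^2\le\kappa\delta$,
$$\mathbf E\big[\|\nabla\hat{\mathcal R}_N\|_2^2\big]\le2\,\mathbf E\big[\|\nabla\mathcal R_N\|_2^2\big]+\kappa\,\varepsilon^2Mc_N^2\le\kappa\,\delta\,\sigma_N^2. \tag{17}$$
The variable $\hat{\mathcal R}_N$ is centered, so item 2 follows from (17) and the Poincaré inequality. Finally,
$$\partial_K\hat{\mathcal R}_N=-\varepsilon\Big(\langle\Psi_K\rangle+\frac{U_N}{(NM)^{1/2}}J_K\Big).$$
Dividing (17) by $\varepsilon^2=\beta^2N/M$ gives item 3. □

PROOF OF COROLLARY 3.2. Set
$$Y_N=\big((\mu_4-1)M\big)^{-1/2}\sum_K(J_K^2-1).$$
This variable has variance $1$ and does not depend on $\beta$. By item 2 of Theorem 3.1, the $L^2$ distance between $\sigma_N^{-1}(F_N-\mathbf E[F_N])$ and $Y_N$ is at most $\kappa\delta^{1/2}$. By the $L^1$ Berry–Esseen bound for i.i.d. sums, the $1$-Wasserstein distance between $Y_N$ and $Y$ is at most $\kappa M^{-1/2}$. This proves the statements on the variance, the rate and the joint limit. The second relation in (12) follows from item 3 and the triangle inequality.

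It remains to prove the first relation in (12). Let $X=F_N-\mathbf E[F_N]$, so that the annealed gap equals $\log\mathbf E[e^X]$. Taylor's formula gives
$$\Big|\mathbf E[e^X]-1-\tfrac12\mathbf E[X^2]\Big|\le\mathbf E\big[|X|^3e^{|X|}\big].$$
By Proposition 2.4, $X$ is a Lipschitz function of $J$ with constant $\kappa\delta^{1/2}$, which tends to $0$. Hence (10) shows that $\mathbf E[X^6e^{2|X|}]\le\kappa$ for large $N$.

By (15), $\sigma_N\to0$. Put $\tau=A\delta^{1/2}\log(1/\sigma_N)$, where the constant $A$ is large enough for (10) to give $\mathbf P(|X|>\tau)\le\kappa\sigma_N^6$. Using (15) again,
$$\tau\le\kappa\,\delta^{1/2}\log(N/\delta)\longrightarrow0 .$$
We split the expectation according to whether $|X|\le\tau$, and use the Cauchy–Schwarz inequality on the complementary event. This yields
$$\mathbf E\big[|X|^3e^{|X|}\big]\le\tau e^\tau\,\mathbf E[X^2]+\kappa\,\sigma_N^3=o(\sigma_N^2).$$
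Since $\mathbf E[X^2]\sim\sigma_N^2$, we conclude that $\log\mathbf E[e^X]\sim\sigma_N^2/2$. □
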